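\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbH}{\mathbb{H}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Kodaira vanishing on threefolds in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F17, 14G17, 14J30, 14C20}
\keywords{positive characteristic, Kodaira vanishing, threefold, plurigenera, Deligne--Lusztig variety}

\begin{document}

\begin{abstract}
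We show that Kodaira vanishing holds for an ample divisor $L$ on a smooth projective threefold $X$ whenever $L-2K_X$ is nef and the characteristic exceeds an absolute constant. No liftability and no bound on the volume are assumed. In particular, $H^i(X,mK_X)=0$ for $i>0$ and $m\geq 3$ when $K_X$ is ample. In the other direction, in every large characteristic we construct a threefold which violates Kodaira vanishing although $43L-K_X$ is ample.
\end{abstract}

\maketitle

\section{Introduction}

Many effective results about linear systems rest on the Kodaira vanishing theorem. By Raynaud (\cite{Raynaud}), this theorem is false in every positive characteristic. By Deligne and Illusie (\cite{DI}), it is true when the variety lifts modulo $p^2$ and has dimension at most $p$, but liftability is hard to check. It is thus natural to ask for a \emph{numerical} condition which implies the vanishing.

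In cohomological degree one there is a good answer, due to Tango, Ekedahl and Koll\'ar. Let $L$ be an ample divisor on a smooth projective variety $X$ of dimension $n\geq 2$, and suppose that $\tau L-K_X$ is nef. Then \cite[Theorem II.6.2]{Kollar} gives
\begin{equation}\label{eq:kollar}
H^1(X,\mcO_X(-L))=0\quad\text{for } p>2n+\tau+1 .
\end{equation}
For surfaces no other degree matters. Ekedahl determined the cohomology of pluricanonical bundles on minimal surfaces of general type (\cite{Ekedahl88}). Di Cerbo and Fanelli obtained effective very ampleness and vanishing on smooth surfaces (\cite{DCF}). Witaszek proved bounds of this kind on singular surfaces, among them the vanishing of the higher cohomology of Cartier divisors $3K_X+14A+N$, with $A$ ample Cartier and $N$ nef (\cite{Witaszek}).

On a threefold there is a second group, $H^2(X,\mcO_X(-L))$, and these methods do not reach it. Kawakami and Tanaka proved the vanishing in degree one for threefolds with nef anticanonical divisor when $p>5$ (\cite{KT}), and Jiang studied threefolds of Fano type in large characteristic (\cite{Jiang}). For the case of Calabi--Yau threefolds, see the survey \cite{Takayama}. Our main theorem applies to threefolds of general type as well.

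\begin{theorem}\label{thm:main}
For every real number $\lambda>1$ there is a constant $p_0(\lambda)$ with the following property. Let $X$ be a smooth projective threefold over an algebraically closed field of characteristic $p>p_0(\lambda)$, and let $L$ be an ample divisor such that $L-\lambda K_X$ is nef. Then
\[
H^i(X,\mcO_X(K_X+L))=0\quad\text{for all } i>0 .
\]
\end{theorem}

The pairs $(X,L)$ in the theorem have unbounded volume, so the statement cannot be obtained by spreading out from characteristic zero.

\begin{corollary}\label{cor:main}
Let $X$ be a smooth projective threefold in characteristic $p>p_0(2)$, let $A$ be an ample divisor, let $N$ be a nef divisor, and let $i>0$.
\begin{enumerate}
\item We have $H^i(X,3K_X+9A+N)=0$.
\item If $K_X$ is ample, then $H^i(X,mK_X)=0$ for all $m\geq 3$.
\item If $-K_X$ is nef, then $H^i(X,K_X+A)=0$.
\end{enumerate}
Moreover, the plurigenera $P_m$ with $m\geq3$ are locally constant in every smooth projective family of canonically polarized threefolds whose residue characteristics are zero or greater than $p_0(2)$.
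\end{corollary}

In view of \eqref{eq:kollar}, one might expect Theorem \ref{thm:main} to hold for every $\lambda>0$. This is not so.

\begin{theorem}\label{thm:example}
In every sufficiently large characteristic there exist a smooth projective threefold $X$ and a divisor $L$ such that $K_X$, $L$ and $43L-K_X$ are ample, but $H^1(X,\mcO_X(K_X+L))\neq 0$.
\end{theorem}

Hence Kodaira vanishing on threefolds in large characteristic is governed by a positive threshold for $\lambda$, which lies between $1/43$ and $1$. For surfaces the corresponding threshold is zero.

Both theorems follow from Theorem \ref{thm:general}, which holds in every dimension $n\geq 3$. It says that, once $p$ is large compared with $\tau$,
\[
H^2(X,\mcO_X(-L))\simeq H^0(X,\Omega^1_X(-L)),
\]
and that the right-hand side vanishes if $K_X\cdot L^{n-1}/L^n$ stays below $1$ by a fixed margin.

The argument has three steps. First, we need very ampleness and Serre vanishing with bounds depending only on $n$ and $\tau$ (see \cite{Rosler} for a discussion of this problem), and we prove these in full. Together with the Cartier isomorphism, used as in \cite{DI}, they give the displayed isomorphism. Next, a nonzero map $\mcO_X(L)\to\Omega^1_X$ produces a foliation of positive degree. The method of Miyaoka and Shepherd-Barron (\cite{Miyaoka}, \cite{SB}) then covers $X$ by rational curves of bounded degree. Finally, we show that for large $p$ these curves can be chosen to be free, which is incompatible with the existence of the map. The examples in Theorem \ref{thm:example} are tame covers of a Deligne--Lusztig threefold.

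Our constants are computable, but very large. We do not decide whether $H^1(X,2K_X)$ vanishes on canonically polarized threefolds. In dimension at least four, we prove Kodaira vanishing only for $H^1(X,\mcO_X(-L))$ and $H^2(X,\mcO_X(-L))$.

Section 2 collects the results that we quote. Section 3 contains the effective bounds, and Section 4 deals with rational curves. The main theorem and its generalization are proved in Section 5, and the examples are constructed in Section 6.

\section{Preliminaries}

Throughout, $X$ is a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of characteristic $p>0$, and $F$ is the absolute Frobenius. We do not distinguish between divisors and line bundles. We write $D\preceq D'$ if $D'-D$ is nef.

If $H$ is very ample, then $\Omega^1_X(2H)$ is globally generated. Hence $K_X+2nH$ is nef. Since $T_X\simeq\Omega_X^{n-1}(-K_X)$, the sheaf $T_X(K_X+2nH)$ is globally generated too. We also recall that a coherent sheaf $\mcE$ with $H^i(X,\mcE(-iH))=0$ for all $i>0$ is globally generated (\cite[Theorem 1.8.5]{Laz}).

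The Seshadri constant of an ample divisor $M$ at a point $x$ is
\[
\varepsilon(M;x)=\inf_{C\ni x}\frac{M\cdot C}{\mult_x C},
\]
where $C$ runs over the integral curves through $x$.

\begin{theorem}[{\cite[Corollary 3.2]{MS}}]\label{thm:MS}
If $M$ is ample and $\varepsilon(M;x)>2n$ for every $x\in X$, then $K_X+M$ is very ample.
\end{theorem}

We use B\'ezout's theorem in the following form. It will be important that the field need not be perfect.

\begin{lemma}\label{lem:bezout}
Let $K$ be any field. Let $V$ be a closed subset of $\mbP^r_K$ or $\mbA^r_K$ defined by any number of polynomials of degree at most $d$, where $d\geq1$. Then every irreducible component of $V$, with its reduced structure, has degree at most $d^r$ over $K$.
\end{lemma}
\begin{proof}
Impose the equations one at a time. By B\'ezout's theorem, the sum of the numbers $d^{\dim Y}\deg Y$ over the irreducible components $Y$ never increases. Initially it equals $d^r$.
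\end{proof}

\subsection{Slopes}
Fix an ample divisor $L$. For a torsion-free sheaf $\mcE$ we use the normalized slope
\[
\mu(\mcE)=\frac{c_1(\mcE)\cdot L^{n-1}}{\rk(\mcE)\,L^n},
\]
and we denote the extremal slopes of the Harder--Narasimhan filtration by $\mu_{\max}$ and $\mu_{\min}$. The sequence $\mu_{\min}(F^{e*}\mcE)/p^e$ is non-increasing. Let $\overline\mu_{\min}(\mcE)$ be its limit.

\begin{theorem}[{\cite[Corollary 2.5, Theorems 2.7 and 6.1]{Langer04}}]\label{thm:langer}
Let $\mcE$ be a torsion-free sheaf, and let $B$ be a nef divisor such that $T_X(B)$ is globally generated. Then
\[
\overline\mu_{\min}(\mcE)\geq\mu_{\min}(\mcE)-\frac{\rk(\mcE)-1}{p-1}\cdot\frac{B\cdot L^{n-1}}{L^n},
\]
and $\overline\mu_{\min}\big((\mcE\otimes\mcE)/\mathrm{torsion}\big)=2\overline\mu_{\min}(\mcE)$.
\end{theorem}

\subsection{Foliations and rational curves}\label{ss:foliations}
A \emph{foliation} is a saturated subsheaf $\mcF\subseteq T_X$ closed under Lie brackets and $p$-th powers. By \cite{Ekedahl87}, it determines a factorization of $F$ into finite morphisms
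\[
X\xrightarrow{\ \pi\ }Y\xrightarrow{\ \rho\ }X,
\]
with $Y$ normal. Let $X^\circ$ be the open set on which $\mcF$ is a subbundle; its complement has codimension at least two. Then $\pi(X^\circ)$ is smooth, and on $X^\circ$ we have
\[
\pi^*K_Y\sim K_X-(p-1)c_1(\mcF).
\]

\begin{theorem}[{Bend and break, \cite[Theorem II.5.8]{Kollar}}]\label{thm:bb}
Let $Y$ be a projective variety with a nef divisor $M$, and let $f\colon C\to Y$ be a morphism from a smooth projective curve. Assume that $Y$ is smooth along $f(C)$ and that $\deg f^*K_Y<0$. Then every point of $f(C)$ lies on a rational curve $\Gamma$ with
\[
M\cdot\Gamma\leq 2\dim Y\,\frac{\deg f^*M}{-\deg f^*K_Y}.
\]
\end{theorem}

\section{Effective vanishing and very ampleness}

In this section the characteristic is arbitrary. We say that a divisor $A$ is \emph{quadratic} if it is very ample and the image of $X$ under $|A|$ is set-theoretically an intersection of quadrics. Our aim is the following statement.

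\begin{proposition}\label{prop:effective}
For every $n$ there is a constant $c(n)$ with the following property. Let $L$ be an ample divisor on $X$, and let $\tau$ be a positive integer with $K_X\preceq\tau L$. Then
\begin{enumerate}
\item $aL$ is quadratic for some integer $a$ with $\tau\leq a\leq c(n)\tau$, and
\item $H^j(X,\Omega^b_X(-mL))=0$ for all $j<n$, all $b$, and all $m\geq c(n)\tau$.
\end{enumerate}
\end{proposition}

We first treat very ample polarizations, and then bound the least very ample multiple of $L$.

\subsection{Very ample polarizations}

\begin{lemma}\label{lem:koszul}
Let $\mcE$ be a vector bundle, let $B$ be a divisor, and let $W\subseteq H^0(X,B)$ be a subspace without base points. Suppose that multiplication by every $w\in W$ is zero on $H^i(X,\mcE(tB))$ for all $i>0$ and $t\geq0$. Then $H^i(X,\mcE(tB))=0$ for all $i>0$ and $t\geq 2n-1$.
\end{lemma}
\begin{proof}
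We prove the vanishing for $1\leq i\leq n$ and $t\geq 2(n-i)+1$ by descending induction on $i$. Consider the exact Koszul complex
\[
\cdots\to\textstyle\bigwedge^2W\otimes\mcE((t-2)B)\to W\otimes\mcE((t-1)B)\to\mcE(tB)\to0 .
\]
By induction, $H^{i+j}(X,\mcE((t-j-1)B))=0$ for all $j\geq1$. Therefore the map
\[
W\otimes H^i(X,\mcE((t-1)B))\to H^i(X,\mcE(tB))
\]
is surjective. By assumption, it is also zero.
\end{proof}

In the next lemma, the use of regularity for Frobenius pushforwards follows Keeler (\cite{Keeler}), and part (3) is a set-theoretic form of a theorem of Mumford (\cite{Mumford}).

\begin{lemma}\label{lem:veryample}
Let $H$ be a very ample divisor with $K_X\preceq H$, and put $s=2n(n+2)$.
\begin{enumerate}
\item If $M\succeq sH$, then $H^i(X,M)=0$ for all $i>0$.
\item There is a constant $c'(n)$ such that $H^j(X,\Omega_X^b(-M))=0$ for all $j<n$, all $b$, and all $M\succeq c'(n)H$.
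\item The divisor $(n+2)sH$ is quadratic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $B=(n+2)H$. By duality for the Frobenius morphism,
\[
\mathcal{H}om(F^e_*\mcO_X,\mcO_X(B))\simeq F^e_*\mcO_X\big(K_X+p^e(B-K_X)\big).
\]
The divisors $B-K_X-iH$ are ample for $i\leq n$. By Serre vanishing and regularity, the above sheaf is therefore globally generated for $e\gg0$. Evaluation at $1$ maps it onto $\mcO_X(B)$, since the Frobenius splits locally.

Let $W_e\subseteq H^0(X,B)$ be the image of its global sections. The spaces $W_e$ decrease, so they stabilize to a subspace $W$ without base points. For every $w\in W$ and every $e$, multiplication by $w$ factors as
\[
\mcO_X\to F^e_*\mcO_X\to\mcO_X(B).
\]
If $M'$ is ample and $i>0$, then $H^i(X,F^e_*\mcO_X\otimes \mcO_X(M'))=H^i(X,p^eM')=0$ for $e\gg0$. Thus $w$ acts by zero on $H^i(X,M')$. Now apply Lemma \ref{lem:koszul} to the ample line bundle $\mcE=\mcO_X(M-(2n-1)B)$.

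(2) The bundle $\mcE=\Omega^b_X(2bH)$ is globally generated. Let $r$ be its rank, and let $B$ now denote its determinant, which is nef. The determinants of the maps $\sigma\colon\mcO_X^r\to\mcE$ span a subspace of $H^0(X,B)$ without base points. By Cramer's rule, multiplication by $\det\sigma$ factors as
\[
\mcE^\vee\to\mcO_X^r\to\mcE^\vee(B).
\]
By (1), it acts by zero on $H^i(X,\mcE^\vee(M'+tB))$ whenever $i>0$, $t\geq0$ and $M'\succeq sH$. Lemma \ref{lem:koszul} gives $H^i(X,\mcE^\vee(M'+(2n-1)B))=0$ for $i>0$.

By Serre duality, the required vanishing therefore holds as soon as
\[
M+K_X+2bH-(2n-1)B\succeq sH .
\]
We have $-2nH\preceq K_X\preceq H$, and $B$ is a combination of $K_X$ and $H$ whose coefficients depend only on $n$ and $b$. This yields $c'(n)$.

(3) Put $B=sH$ and $A=(n+2)B$. The $2\times2$ minors of the multiplication map
\[
H^0(X,B)\times H^0(X,A-B)\to H^0(X,A)
\]
are quadrics containing $X$. Consider a common zero of these quadrics, given by a nonzero linear form $\ell$ on $H^0(X,A)$. The bilinear form $(u,v)\mapsto\ell(uv)$ has rank at most one. Hence there is a hyperplane $W\subset H^0(X,B)$ such that $\ell$ vanishes on $W\cdot H^0(X,A-B)$.

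As $B$ is very ample, the base ideal $\mathfrak b$ of $W$ is either $\mcO_X$ or the maximal ideal of a point. The Koszul complex
\[
\cdots\to\textstyle\bigwedge^2W\otimes\mcO_X(A-2B)\to W\otimes\mcO_X(A-B)\to\mathfrak b\otimes\mcO_X(A)\to0
\]
is exact away from a finite set, and its last map is surjective. By (1), $H^{j-1}(X,A-jB)=0$ for $2\leq j\leq n+1$. Chasing through the complex, we see that the kernel of the last map has no $H^1$. Consequently,
\[
W\cdot H^0(X,A-B)=H^0(X,\mathfrak b\otimes\mcO_X(A)).
\]
Since $\ell\neq0$, the ideal $\mathfrak b$ defines a point $x\in X$, and $\ell$ is proportional to evaluation at $x$.
\end{proof}

\subsection{The least very ample multiple}

The next lemma bounds Seshadri constants by means of osculating spaces. For other bounds in terms of defining equations, see \cite{IM}.

\begin{lemma}\label{lem:osculating}
Let $A$ be a quadratic divisor, let $t\geq1$ be an integer, and put $r=\binom{n+t-1}{n}$. If $A\cdot C>2^r$ for every curve $C\subset X$, then $\varepsilon(A;x)\geq t$ for every $x\in X$.
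\end{lemma}
\begin{proof}
Embed $X$ by $|A|$. The sections of $A$ vanishing to order at least $t$ at $x$ form a subspace of codimension at most $r$. Their common zeros form a linear space $\Lambda$ of dimension less than $r$. The set $X\cap\Lambda$ is cut out in $\Lambda$ by quadrics, so by Lemma \ref{lem:bezout} its components have degree at most $2^r$. A component of positive dimension would contain a curve of degree at most $2^r$. Hence $X\cap\Lambda$ is finite.

Thus, for every integral curve $C\subset X$ through $x$, some section of $A$ vanishes to order at least $t$ at $x$ without vanishing on $C$. This gives $A\cdot C\geq t\mult_xC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:effective}]
Put $H=\tau L$, and let $m$ be the least positive integer for which $mH$ is very ample. By Lemma \ref{lem:veryample}, applied to $mH$, it suffices to bound $m$ in terms of $n$. Set
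\[
\beta=2n(n+2)^2,\qquad t=8n\beta,\qquad r=\binom{n+t-1}{n}.
\]
We claim that $m\leq2^r$.

Suppose not; in particular $m\geq3$. The divisor $A=\beta mH$ is quadratic by Lemma \ref{lem:veryample}(3), and it has degree greater than $2^r$ on every curve. By Lemma \ref{lem:osculating}, $\varepsilon(H;x)\geq 8n/m$ for all $x$. The divisor
\[
M=(m-1)H-K_X\succeq(m-2)H
\]
is therefore ample, with $\varepsilon(M;x)\geq8n(m-2)/m>2n$ for all $x$. By Theorem \ref{thm:MS}, $(m-1)H$ is very ample. This contradicts the choice of $m$.
\end{proof}

\section{Rational curves of bounded degree}

\subsection{Existence}
We follow \cite{Miyaoka} and \cite{SB}. The point is that Proposition \ref{prop:effective} makes the required lower bound on $p$ independent of $X$.

\begin{proposition}\label{prop:curves}
For all $n$, $\tau$ and $\delta\in(0,1]$ there is a constant $p_1(n,\tau,\delta)$ with the following property. Let $L$ be an ample divisor such that
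\[
K_X\preceq\tau L,\qquad K_X\cdot L^{n-1}\leq(1-\delta)L^n,\qquad H^0(X,\Omega_X^1(-L))\neq0 .
\]
If $p>p_1(n,\tau,\delta)$, then a general point of $X$ lies on a rational curve of $L$-degree at most $4n^2/\delta$.
\end{proposition}
\begin{proof}
By assumption, there is a nonzero map $T_X\to\mcO_X(-L)$. Its kernel $\mathcal G$ has rank $n-1$, and
\[
c_1(\mathcal G)\cdot L^{n-1}\geq(L-K_X)\cdot L^{n-1}\geq\delta L^n .
\]
Let $\mcF\subseteq T_X$ be the first step of the Harder--Narasimhan filtration, and put $\mu=\mu(\mcF)$. Then $\mcF$ is saturated and semistable, and $\mu\geq\delta/n$.

We claim that $\mcF$ is a foliation. This is clear if $\mcF=T_X$. Otherwise, $T_X/\mcF$ is torsion-free with $\mu_{\max}(T_X/\mcF)<\mu$. Let $a\leq c(n)\tau$ be as in Proposition \ref{prop:effective}. Theorem \ref{thm:langer}, with $B=K_X+2naL$, gives
\[
\overline\mu_{\min}(\mcF)\geq\mu-\frac{(n-1)(2na+1)}{p-1}\geq\frac{\mu}{2},
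\]
provided that $p$ is large in terms of $n$, $\tau$ and $\delta$. It follows that
\[
\mu_{\min}\big((\mcF\otimes\mcF)/\mathrm{torsion}\big)\geq\mu
\quad\text{and}\quad
\mu_{\min}(F^*\mcF)\geq p\mu/2\geq\mu .
\]
Hence the $\mcO_X$-linear map $\mcF\otimes\mcF\to T_X/\mcF$ induced by the Lie bracket is zero. The $p$-th power then induces an $\mcO_X$-linear map $F^*\mcF\to T_X/\mcF$, which is zero as well. This proves the claim.

Take $\pi$, $\rho$, $Y$ and $X^\circ$ as in \S\ref{ss:foliations}. A general point $x\in X$ lies on a smooth curve $C\subset X^\circ$ which is a complete intersection of members of $|aL|$. We have $\pi^*\rho^*L\sim pL$, and for $p\geq 2+2n/\delta$,
\[
\frac{-\pi^*K_Y\cdot C}{L\cdot C}\geq\frac{(p-1)\delta}{n}-1\geq\frac{p\delta}{2n}.
\]
By Theorem \ref{thm:bb}, the point $\pi(x)$ lies on a rational curve $\Gamma\subset Y$ with $\rho^*L\cdot\Gamma\leq4n^2/\delta$. Then $\rho(\Gamma)$ is a rational curve through $x$, and its $L$-degree is at most $\rho^*L\cdot\Gamma$.
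\end{proof}

\subsection{Freeness}
In positive characteristic, a covering family of rational curves need not have a free member. The next result finds free curves when $p$ is large compared with the degree of the curves, whatever the degree and the codimension of $X$ may be. We describe curves by their jets at a point; compare the use of jets to count curves through a general point in \cite{Hwang}.

\begin{proposition}\label{prop:free}
Let $A$ be a quadratic divisor. Suppose that a general point of $X$ lies on a rational curve of $A$-degree at most $d$, and that
\[
p>(2d+1)^{(2n+1)d}.
\]
Then, for a general point $x\in X$, there is a nonconstant morphism $f\colon\mbP^1\to X$ such that $f(0)=x$ and $f^*T_X$ is nef.
\end{proposition}
\begin{proof}
Let $K=k(X)$, and let $\eta\in X_K(K)$ be the generic point. Embed $X_K$ in $\mbP^N_K$ by $|A|$. Choose coordinates so that $\eta=(1:0:\dots:0)$, and so that the first $n$ of the affine coordinates $z_1,\dots,z_N$ are local parameters of $X_K$ at $\eta$. In the completed local ring we have
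\[
z_j=\varphi_j(z_1,\dots,z_n)\qquad(1\leq j\leq N),
\]
where the $\varphi_j$ are power series over $K$ without constant term.

Consider the affine space of dimension $(2n+1)d$ over $K$ which parametrizes the following data:
\begin{itemize}
\item a polynomial $q(t)$ of degree at most $d$ with $q(0)=1$, and
\item an $n$-tuple $\gamma(t)$ of polynomials of degree at most $2d$ with $\gamma(0)=0$.
\end{itemize}
Let $V$ be the closed subset on which, for every $j$, the coefficients of $t^{d+1},\dots,t^{2d}$ in $q(t)\varphi_j(\gamma(t))$ vanish. These equations have degree at most $2d+1$. Let $V^\circ\subseteq V$ be the open subset where $\gamma\neq0$.

\emph{Step 1: points of $V^\circ$ give curves.} Let $(q,\gamma)$ be a point of $V^\circ$ over an extension $K'$ of $K$. There are polynomials $P_j\in K'[t]$ of degree at most $d$ with
\[
P_j\equiv q\,\varphi_j(\gamma)\pmod{t^{2d+1}} .
\]
If $Q$ is a quadratic form vanishing on $X_K$, then
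\[
Q(q,P_1,\dots,P_N)\equiv q^2\,Q(1,\varphi_1(\gamma),\dots,\varphi_N(\gamma))=0\pmod{t^{2d+1}} .
\]
The left-hand side has degree at most $2d$, so it is zero. Since $A$ is quadratic, $(q:P_1:\dots:P_N)$ defines a morphism $\mbP^1_{K'}\to X_{K'}$ which sends $0$ to $\eta$. It is nonconstant because $\gamma\neq0$.

\emph{Step 2: $V^\circ$ is not empty.} Nonconstant morphisms $\mbP^1\to X$ of degree at most $d$ form a scheme of finite type. By assumption, evaluation at $0$ maps this scheme dominantly to $X$. Hence over $\overline K$ there is such a morphism sending $0$ to $\eta$. Write it as $(q:P_1:\dots:P_N)$, with polynomials of degree at most $d$ and with $q(0)=1$. Let $\gamma$ be the truncation of $(P_1/q,\dots,P_n/q)$ modulo $t^{2d+1}$. Then $q\,\varphi_j(\gamma)\equiv P_j$ modulo $t^{2d+1}$ for all $j$, so $(q,\gamma)\in V(\overline K)$. If $\gamma$ were zero, then all the $P_j$ would be zero and the morphism would be constant.

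\emph{Step 3: $V^\circ$ has a separable point.} Let $Y$ be an irreducible component of $V$ over $K$ which meets $V^\circ$, with its reduced structure. By Lemma \ref{lem:bezout},
\[
\deg Y\leq(2d+1)^{(2n+1)d}<p .
\]
As $K$ is infinite, a general linear projection is a finite morphism $Y\to\mbA_K^{\dim Y}$ of degree at most $\deg Y$. Its degree is less than $p$, so it is generically \'etale. Thus $Y$ is generically smooth over $K$, and $Y\cap V^\circ$ has a point over a finite separable extension $K'$ of $K$.

\emph{Step 4: conclusion.} Spread out the morphism attached to this point in Step 1. We get an \'etale morphism $h\colon U\to X$ from a variety $U$, and a family $g\colon\mbP^1\times U\to X$ of nonconstant morphisms $g_u$ with $g_u(0)=h(u)$. Differentiating $g$ along $U$ gives a linear map
\[
T_uU\to H^0(\mbP^1,g_u^*T_X).
\]
Its composition with evaluation at $0$ is the isomorphism $dh_u$. So $g_u^*T_X$ is generated by global sections at $0$, and hence has no summand of negative degree.
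\end{proof}

\section{A generalization of the main theorem}

\begin{theorem}\label{thm:general}
Let $X$ be a smooth projective variety of dimension $n\geq3$ in characteristic $p$. Let $L$ be an ample divisor, and let $\tau$ be a positive integer such that $\tau L-K_X$ is nef.
\begin{enumerate}
\item If $p\geq c(n)\tau$, then $H^1(X,\mcO_X(-L))=0$ and
\[
H^2(X,\mcO_X(-L))\simeq H^0(X,\Omega_X^1(-L)).
\]
\item For every $\delta\in(0,1]$ there is a constant $p_2(n,\tau,\delta)$ such that, if $K_X\cdot L^{n-1}\leq(1-\delta)L^n$ and $p>p_2(n,\tau,\delta)$, then
\[
H^i(X,\mcO_X(-L))=0\quad\text{for } i\leq2 .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Consider the complex of $\mcO_X$-modules
\[
\mathcal C=F_*\Omega^\bullet_X\otimes\mcO_X(-L).
\]
By the projection formula and Proposition \ref{prop:effective}(2), its terms satisfy
\[
H^j(X,\mathcal C^b)=H^j(X,\Omega^b_X(-pL))=0\quad\text{for } j<n .
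\]
Since $n\geq3$, we obtain $\mbH^1(X,\mathcal C)=\mbH^2(X,\mathcal C)=0$.

The Cartier isomorphism identifies the cohomology sheaves of $\mathcal C$ with the sheaves $\Omega^b_X(-L)$. The exact sequence of low degree terms of the spectral sequence
\[
E_2^{a,b}=H^a(X,\Omega_X^b(-L))\Longrightarrow\mbH^{a+b}(X,\mathcal C)
\]
reads
\begin{multline*}
0\to H^1(X,\mcO_X(-L))\to\mbH^1(X,\mathcal C)\to H^0(X,\Omega^1_X(-L))\\
\to H^2(X,\mcO_X(-L))\to\mbH^2(X,\mathcal C).
\end{multline*}
Both assertions follow.

(2) Put $d=\lceil4n^2c(n)\tau/\delta\rceil$, and let $p_2(n,\tau,\delta)$ be the largest of the numbers
\[
c(n)\tau,\qquad p_1(n,\tau,\delta),\qquad(2d+1)^{(2n+1)d}.
\]
By (1), it is enough to show that $H^0(X,\Omega^1_X(-L))=0$. Suppose that $\omega$ is a nonzero section.

Choose a quadratic divisor $A=aL$ with $a\leq c(n)\tau$. By Proposition \ref{prop:curves}, a general point of $X$ lies on a rational curve of $A$-degree at most $d$. By Proposition \ref{prop:free}, there is a nonconstant morphism $f\colon\mbP^1\to X$ such that $f^*T_X$ is nef and $\omega$ does not vanish at $f(0)$. But the bundle $f^*(\Omega^1_X(-L))$ is a direct sum of line bundles of negative degree, so it has no nonzero section. This is a contradiction.
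\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $K_X\preceq\lambda^{-1}L\preceq L$. Apply Theorem \ref{thm:general}(2) with $n=3$, $\tau=1$ and $\delta=1-\lambda^{-1}$, and use Serre duality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{thm:main} with $\lambda=2$, and with $L$ equal to $2K_X+9A+N$, $(m-1)K_X$ and $A$, respectively. The first of these divisors is ample, because $K_X+4A$ is nef by Mori's cone theorem.

In a family as in the statement, (2) and Kodaira vanishing in characteristic zero give $P_m=\chi(mK)$ on every geometric fibre for $m\geq3$. The Euler characteristic is locally constant.
\end{proof}

\section{Counterexamples in large characteristic}

We now prove Theorem \ref{thm:example}. By Theorem \ref{thm:general}(1), we need an ample subsheaf of $\Omega^1_X$ which is comparable to $K_X$, uniformly in $p$. We start from a compactified Deligne--Lusztig variety (\cite[\S9]{DL}), namely the one attached to the three-dimensional Drinfeld half-space. The positivity of its logarithmic cotangent bundle was studied by Langer (\cite{Langer19}). We derive the facts we need directly. Assume throughout that $p\geq17$.

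\subsection{The Deligne--Lusztig threefold}
Let $\Fl$ be the variety of complete flags $0=V_0\subset V_1\subset V_2\subset V_3\subset V_4=k^4$. Let $\Phi\colon\Fl\to\Fl$ be the $k$-linear Frobenius morphism coming from the standard $\mathbb F_p$-structure. Set
\[
Z=\{(V_\bullet,W_\bullet)\in\Fl\times\Fl\mid W_1\subset V_2,\ W_2\subset V_3\}.
\]
The second projection makes $Z$ a tower of three $\mbP^1$-bundles over $\Fl$: for $i=3,2,1$ in turn, one chooses $V_i$ between $W_{i-1}$ and $V_{i+1}$. The relative tangent bundles of the three steps are
\[
T_i=\mathcal{H}om(V_i/W_{i-1},\,V_{i+1}/V_i).
\]
The condition $V_i=W_i$ defines a section of the corresponding step. Its preimage $Z_i\subset Z$ is the zero scheme of the map
\[
W_i/W_{i-1}\to V_{i+1}/V_i .
\]
The divisor $Z_1+Z_2+Z_3$ has simple normal crossings relative to $\Fl$.

Since $d\Phi=0$, the graph of $\Phi$ has the same tangent spaces as the fibres of the second projection $\Fl\times\Fl\to\Fl$. It is therefore transversal to $Z$ and to all intersections of the $Z_i$. It meets $Z$, for instance at the flags defined over $\mathbb F_p$. Let $Y$ be a connected component of the intersection, regarded as a subvariety of the first factor. Then $Y$ is a smooth projective threefold with $T_Y=T_{Z/\Fl}|_Y$. The divisors $D_i=Z_i|_Y$ are smooth, and their sum has simple normal crossings.

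Put $H_i=-c_1(V_i)$ on $Y$, so that $H_0=H_4=0$, and put $H=H_1+H_2+H_3$. Every combination of $H_1$, $H_2$, $H_3$ with positive integer coefficients is very ample. On $Y$ we have $W_i\simeq F^*V_i$, and hence
\begin{align*}
D_i&\sim(p+1)H_i-H_{i+1}-pH_{i-1},\\
T_i&\sim2H_i-H_{i+1}-pH_{i-1}\sim D_i-(p-1)H_i,\\
K_Y&\sim-(T_1+T_2+T_3)\sim(p-2)H_1+(p-1)H_2-H_3 .
\end{align*}

The first step of the tower gives a surjection $T_Y\to T_3$, which kills the tangent spaces of $D_3$. Dually, we get an inclusion
\begin{equation}\label{eq:form}
\mcO_Y\big((p-1)H_3-D_3\big)\hookrightarrow\Omega^1_Y .
\end{equation}
If $x$ is a local equation of $D_3$, then the image of \eqref{eq:form} is generated by a form $u\,dx+x\omega'$, where $u$ and $\omega'$ are regular.

\subsection{A tame cover}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We use Kawamata's covering construction (\cite[Lemma 3.19]{EV}). For $i=2,3$, the divisor $3pH-D_i$ is very ample. Choose general members $G_{i1},G_{i2},G_{i3}$ of its linear system, so that
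\[
\Delta=D_2+D_3+\sum_{i,j}G_{ij}
\]
has simple normal crossings. Let $\pi\colon X\to Y$ be the normalization of $Y$ in the compositum of the six cyclic triple covers defined by the divisors $D_i+G_{ij}\sim3pH$.

At each point of $D_i$, at least one of $G_{i1},G_{i2},G_{i3}$ is absent. So, \'etale locally, $\pi$ is obtained by extracting a cube root of the equation of each branch of $\Delta$. Hence $X$ is smooth, $\pi$ is separable, and $\pi^*D_i=3E_i$ for effective divisors $E_2$ and $E_3$. Furthermore,
\begin{align*}
K_X&\sim_{\mbQ}\pi^*\big(K_Y+\tfrac23\Delta\big)\sim_{\mbQ}\pi^*\big(K_Y+12pH-\tfrac43(D_2+D_3)\big)\\
&\sim_{\mbQ}\tfrac13\pi^*\big((43p-6)H_1+(39p-7)H_2+(32p-3)H_3\big).
\end{align*}

Define
\[
L=(p-1)\pi^*H_3-E_2-2E_3 .
\]
The formulas for the $D_i$ give
\begin{align*}
L&\sim_{\mbQ}\tfrac13\pi^*\big(pH_1+(p-1)H_2+(p-4)H_3\big),\\
43L-K_X&\sim_{\mbQ}\tfrac13\pi^*\big(6H_1+(4p-36)H_2+(11p-169)H_3\big).
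\end{align*}
Since $p\geq17$, the divisors $K_X$, $L$ and $43L-K_X$ are all ample.

Let $e$ be a local equation of $E_3$. Then $\pi^*x$ is a unit times $e^3$, so $\pi^*(u\,dx+x\omega')$ is divisible by $e^2$. It is nonzero, because $\pi$ is separable. Therefore \eqref{eq:form} induces an inclusion
\[
\mcO_X(L+E_2+E_3)=\mcO_X\big((p-1)\pi^*H_3-E_3\big)\hookrightarrow\Omega^1_X .
\]
In particular, $H^0(X,\Omega^1_X(-L))\neq0$. If $p\geq43\,c(3)$, then Theorem \ref{thm:general}(1) shows that $H^2(X,\mcO_X(-L))\neq0$. By Serre duality, $H^1(X,\mcO_X(K_X+L))\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976).

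\bibitem{DCF} G.~Di Cerbo and A.~Fanelli, \emph{Effective Matsusaka's theorem for surfaces in characteristic $p$}, Algebra Number Theory \textbf{9} (2015).

\bibitem{Ekedahl87} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, 1987.

\bibitem{Ekedahl88} T.~Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES \textbf{67} (1988).

\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem{Hwang} J.-M.~Hwang, \emph{A bound on the number of curves of a given degree through a general point of a projective variety}, Compos. Math. \textbf{141} (2005).

\bibitem{IM} A.~Ito and M.~Miura, \emph{Seshadri constants and degrees of defining polynomials}, arXiv:1301.7633.

\bibitem{Jiang} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristics}, arXiv:2611.32354.

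\bibitem{KT} T.~Kawakami and H.~Tanaka, \emph{Mumford vanishing for threefolds in positive characteristic}, arXiv:2604.13823.

\bibitem{Keeler} D.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008).

\bibitem{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Langer04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem{Langer19} A.~Langer, \emph{Birational geometry of compactifications of Drinfeld half-spaces over a finite field}, Adv. Math. \textbf{345} (2019).

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Miyaoka} Y.~Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, 1987.

\bibitem{Mumford} D.~Mumford, \emph{Varieties defined by quadratic equations}, Questions on algebraic varieties (C.I.M.E., Varenna 1969), Cremonese, 1970.

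\bibitem{MS} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem{Raynaud} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, C.~P.~Ramanujam, a tribute, Springer, 1978.

\bibitem{Rosler} L.~R\"osler, \emph{On Seshadri constants of adjoint divisors on surfaces and threefolds in arbitrary characteristic}, arXiv:2601.16094.

\bibitem{SB} N.~I.~Shepherd-Barron, \emph{Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem{Takayama} Y.~Takayama, \emph{Calabi--Yau threefolds in positive characteristic}, arXiv:1701.07593.

\bibitem{Witaszek} J.~Witaszek, \emph{Effective bounds on singular surfaces in positive characteristic}, Michigan Math. J. \textbf{66} (2017).

\end{thebibliography}

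\end{document}
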